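# A Torelli theorem for the peripheral varieties of hyperbolic 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a hyperbolizable 3-manifold with boundary. Let $L_n(M)$ be the closure of the image of the geometric component of its $\mathrm{PGL}_n\mathbb C$ character variety in the character variety of $\partial M$. We show that if $\partial M$ has a component of genus at least two, then for each large $n$ the single variety $L_n(M)$ determines $M$ up to homeomorphism relative to the boundary. For torus boundary we determine exactly which manifolds have the same $L_n$ for all $n$. In particular, these varieties form a complete invariant of hyperbolic knots. The proofs use volume rigidity and Poincaré series.

## 1. Introduction

A 3-manifold bounded by a surface $\Sigma$ singles out those representations of $\pi_1\Sigma$ that extend over it. How much of the interior do they remember? Dunfield [Du] showed that for a one-cusped hyperbolic manifold, the geometric component of the $\mathrm{PSL}_2\mathbb C$ character variety is birational to its peripheral image. Klaff and Tillmann [KT] treated several cusps, and Agol and Vargas Pallete [AV] treated boundary of higher genus. So, once the manifold is known, the boundary determines a generic representation.

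We show that in high rank the boundary determines the manifold itself. For knots, the rank two peripheral image corresponds to the $A$-polynomial, which detects the unknot [DG, BZ], although its geometric factor does not see mutation [CL]. The closest earlier work on the cusped case is the recent preprint [Q]. It also works near the geometric character in varying rank, shows that quantum higher Teichmüller invariants detect hyperbolic link complements, and treats other cusped manifolds up to commensurability. Our invariant is a classical variety with no marked point, and our main case is boundary of higher genus.

The proof has two parts. We first locate the hyperbolic structure inside the peripheral variety. As in [Du, AV], this uses volume rigidity, but we need it in higher rank and at ideal points. We then reconstruct the Kleinian group from the germ of the variety at that structure. In higher genus the tangent space suffices. It is the graph of a Poincaré series operator, like the derivative of the skinning map [Mc], and in high weight the terms of the series can be separated. For torus boundary we need the whole Taylor series.

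### 1.1. Examples

A handlebody is determined already in rank two, because its meridians are the simple curves with constant character. Rank two cannot be expected to suffice in general, because the hyperelliptic involution of a genus two surface acts trivially on $\mathrm{SL}_2\mathbb C$ characters, and one can mutate along such a surface.

Torus boundary has an ambiguity that persists in all ranks. A one-cusped cover of a one-cusped manifold has no new deformations near the hyperbolic structure. Two such covers that agree on the boundary therefore cannot be distinguished.

### 1.2. Outline

Section 2 treats character varieties, maximal cusps, Poincaré series and volume. Section 3 locates the hyperbolic structure, proves the two parts of the theorem below, and ends with some remarks.

Throughout, a *hyperbolizable* manifold is compact, connected and oriented, has nonempty boundary and nonabelian fundamental group, and admits a complete hyperbolic metric on its interior. Identifications of boundaries preserve orientation.

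**Main Theorem.** *Let $M$ be hyperbolizable with boundary $\Sigma$.*

*(a) Suppose $\Sigma$ has a component of genus at least two. There is $n_0=n_0(M)$ with the following property. If $M'$ is hyperbolizable with boundary $\Sigma$, and $L_n(M')=L_n(M)$ for one $n\ge n_0$, then the identity of $\Sigma$ extends to a homeomorphism $M\to M'$.*

*(b) Suppose $\Sigma$ consists of tori, and $M'$ is hyperbolizable with boundary $\Sigma$. The following are equivalent.*

1. *$L_n(M)=L_n(M')$ for infinitely many $n$.*
2. *$L_n(M)=L_n(M')$ for all $n$.*
3. *$M$ and $M'$ cover a common oriented hyperbolic orbifold with torus cusps, bijectively on cusps. The coverings take each torus of $\Sigma$ to the same cusp and agree on its fundamental group, up to one sign common to all the tori.*

*In particular, two hyperbolic links in $S^3$ with the same $L_n$ in meridian-longitude coordinates, for infinitely many $n$, are isotopic up to reversing all their components.*

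## 2. Background

### 2.1. Character varieties

Put $G=\mathrm{PSL}_2\mathbb C$ and $G_n=\mathrm{PGL}_n\mathbb C$, and let $\iota:G\to G_n$ be the irreducible representation. Let $V_k$ be the space of forms of degree $2k$ in $x,y$. These are also the holomorphic sections of the $k$-th power of the tangent bundle of $\mathbb P^1$, with coordinate $z=y/x$. The zero of a linear form $v$ is written $[v]$.

Identify $\mathfrak{sl}_2$ with $V_1$ so that $e=x^2$ acts as $x\partial_y$, and put $f=y^2$. The Lie algebra of $G_n$ is $V_1\oplus\dots\oplus V_{n-1}$, with $e^k=x^{2k}$ and $f^k=y^{2k}$. We write $\delta A$ for the cocycle $\gamma\mapsto\gamma A-A$.

Let $\rho$ be the holonomy of a complete hyperbolic metric on the interior of $M$, with image $\Gamma$. Choose a primitive curve $\mu_j$ on each boundary torus. Menal-Ferrer and Porti proved the following [MP1, MP2].

* **(C1)** Restriction embeds $H^1(M;V_k)$ as a half-dimensional subspace of $H^1(\Sigma;V_k)$, and is an isomorphism on $H^2$. Deformations of $\iota\rho$ are unobstructed, so its character is a smooth point with tangent space $\bigoplus_{k<n}H^1(M;V_k)$.
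* **(C2)** In finite volume, $H^1(M;V_k)\to\bigoplus_jH^1(\langle\mu_j\rangle;V_k)$ is an isomorphism. Each summand is one-dimensional.

The geometrically finite structures on $M$ without rank one cusps form a connected family. Their characters $[\iota\rho]$ therefore lie on one irreducible component $\chi_0^n(M)$ of the $G_n$ character variety. We define $L_n(M)$ as the Zariski closure of its image in the product of the character varieties of the components of $\Sigma$.

Tori need a smooth chart. Identify the $j$-th cusp group with a lattice $\Lambda_j\subset\mathbb C$ so that $\mu_j=1$ and $\omega$ acts as $\exp(\omega v_j^2)$, for a linear form $v_j$. Take logarithms, use Kostant's slice, and recall that a regular matrix commutes only with polynomials in itself. This shows that every nearby representation of $\Lambda_j$ is conjugate to

$$\omega\mapsto\exp\big(\omega X+\bar\omega\,\varphi(X)\big),\qquad X=e+\sum_k t_kf^k,\quad \varphi(X)=\sum_k\varphi_kX^k, \tag{1}$$

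for unique small $t_k,\varphi_k$, $1\le k<n$. The coordinate directions give the basis

$$\delta w_k,\quad \bar\omega x^{2k}\qquad\text{of } H^1(\Lambda_j;V_k),\qquad\text{where } w_k=\frac{y^{2k+1}}{(2k+1)x}.$$

The first class is nontrivial on $\mu_j$, and the second is trivial on it.

Use these charts for the tori and the character varieties for the other components of $\Sigma$. By (C1), a neighborhood of $[\iota\rho]$ embeds in their product. We call its image the *boundary germ* at $\rho$.

### 2.2. Maximal cusps

Let $\mathcal P$ be a pants decomposition of the non-torus part of $\Sigma$. Call it *admissible* for $M$ if each of its curves meets every meridian on the same component, and no essential annulus has both ends isotopic into $\mathcal P$ or the tori.

Thurston's hyperbolization theorem then gives a geometrically finite structure with $\mathcal P$ parabolic, called a *maximal cusp*. Its convex core is three-dimensional and is bounded by totally geodesic thrice-punctured spheres. It is a limit of structures without rank one cusps [Oh], so its character lies on $\chi_0^n(M)$.

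**Lemma 2.1.** *Let $M_1,M_2,\dots$ be hyperbolizable with boundary $\Sigma$, and suppose $L_{n_m}(M_m)=L_{n_m}(M)$ for some $n_m\ge2$. Then some $\mathcal P$ is admissible for $M$ and for infinitely many $M_m$.*

*Proof.* Let $S$ be a non-torus boundary component of a hyperbolizable manifold. We use two standard facts.

* If $S$ is compressible, every essential annulus misses a meridian on $S$, by an outermost arc argument.
* If $S$ is incompressible, consider the essential annuli that avoid the compressible components. By characteristic submanifold theory, their ends on $S$ all miss one fixed curve, unless the manifold is an $I$-bundle over a closed surface. In that case the bundle involution exchanges the two ends.

A meridian of $M_m$ has trivial character on $L_{n_m}$. In $M$ it is therefore a meridian, or is homotopic into a torus. So in the curve complex of $S$, all meridians of all $M_m$ lie within bounded distance of the set consisting of the meridians of $M$ and one fixed curve.

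If $M_m$ is an $I$-bundle over a closed surface, the same argument shows that $M$ has no meridians. The involution of $M_m$ then fixes a given collection of quasi-Fuchsian boundary characters of $M$, which leaves finitely many possibilities for it. Pass to a subsequence in which at most one involution occurs.

The meridians of $M$ are nowhere dense among projective laminations [Ma]. On each $S$ choose two pseudo-Anosov maps with attracting laminations outside their closure. Arrange that these laminations are distinct, and that no involution above takes one of them to one of them.

High powers of these maps give two pants decompositions of each $S$. They are arbitrarily far from each other, from the meridians of $M$ and from any fixed curve [He], and they share no curves with the images of these decompositions under the involutions. Every resulting choice is admissible for $M$. For each $m$, at least one of these finitely many choices is admissible for $M_m$. ∎

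### 2.3. Poincaré series

For a linear form $v\neq0$, let $\check v$ be the Hermitian-orthogonal form with $\det(v,\check v)=1$, so $|\check v|=|v|^{-1}$. Put $A_v=\check v^{2k+1}/v$. Adding a multiple of $v$ to $\check v$ changes $A_v$ by a polynomial. Hence a $\Gamma$-invariant set $S$ of forms modulo sign, with $\sum|v|^{-2k-2}<\infty$, defines a cocycle

$$b_S(\gamma)=\sum_{v\in S}(\gamma A_v-A_{\gamma v})\in V_k. \tag{2}$$

This is a relative of Sczech's Eisenstein cocycle [Sc].

In finite volume, the elements of the orbits $S_j=\Gamma v_j$ are called *cusp vectors*. Since small cusp neighborhoods embed, $|\det(v,v')|$ is bounded below for distinct cusp vectors, and pairs with bounded determinant form finitely many orbits. There are $O(T^4)$ cusp vectors with $|v|\le T$, so (2) converges for $k\ge2$.

Now let $\Gamma$ be a maximal cusp with pants groups $\Delta_1,\dots,\Delta_q$. The limit circle of $\Delta_j$ bounds a component $D_j^+$ of $\Omega(\Gamma)$ and a complementary disc $D_j^-$. Let $PH^1$ denote the classes that vanish on the curves of $\mathcal P$ and on the $\mu_j$.

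We recall Bers' construction [Be]. A bounded invariant $(0,1)$-form $\nu$ with values in $(T\mathbb P^1)^k$ has a continuous potential $u$, with $\bar\partial u=\nu$. It defines a class $[\nu]=[\delta u]$. This class lies in $PH^1$, because $\gamma u-u$ vanishes at the fixed point of a parabolic $\gamma$. Let $H_j^\pm\subset PH^1(\Delta_j;V_k)$ consist of the classes of forms supported in $D_j^\pm$.

**Lemma 2.2.**

*(i) If $[\nu]=0$ in $H^1(\Delta_j;V_k)$, then $\int_{D_j^\pm}\nu\psi=0$ for every $(k+1)$-differential $\psi$ holomorphic near the closed disc.*

*(ii) $PH^1(\Delta_j;V_k)=H_j^+\oplus H_j^-$.*

*(iii) $PH^1(\Gamma;V_k)\to\bigoplus_jH_j^+$ is an isomorphism. Its domain has dimension $q(k-1)$ and is spanned by the classes $[\sum_\gamma\gamma\nu_0]$, with $\nu_0$ compactly supported in some $D_j^+$.*

*Proof.* An invariant potential vanishes at hyperbolic fixed points, hence on the limit circle. Stokes' theorem gives (i), and cutting the potential along the circle gives $H_j^+\cap H_j^-=0$.

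The Poincaré series of the differentials $\psi$ span the cusp forms of weight $2k+2$, a space of dimension $k-1$. By (i), forms compactly supported modulo $\Delta_j$ give at least $k-1$ dimensions in each of $H_j^\pm$. Since $\dim PH^1(\Delta_j;V_k)=(2k+1)-3$, this proves (ii). It also shows that the classes in (iii) map onto $\bigoplus H_j^+$.

Let $h$ be the number of tori. By (C1), $\dim H^1(\Gamma;V_k)=(2k+1)q/2+h$. By (C2) for the double of the convex core, restriction to the $3q/2+h$ parabolic curves is onto. So $PH^1(\Gamma;V_k)$ has dimension $q(k-1)$, and (iii) follows. ∎

**Lemma 2.3.** *For each $n$, the convex core of a maximal cusp embeds isometrically in a finite volume manifold $N$ such that $H^1(N;V_k)\to H^1(M;V_k)$ is onto for all $k<n$.*

*Proof.* Let $\Pi$ be the group of the double of the core. Put $\Pi_m=K_m\Gamma$, where $K_m$ is a decreasing cofinal sequence of finite index normal subgroups of $\Pi$. The core embeds in $\mathbb H^3/\Pi_m$. The images of $H^1(\Pi_m;V_k)$ in $H^1(\Gamma;V_k)$ increase, so they stabilize. The double already accounts for the quotient by $PH^1$. It remains to obtain $PH^1$, which is zero for $k=1$.

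Let $k\ge2$, and let $v$ be a cusp vector of $\Pi$ with $[v]\in\Omega(\Gamma)$. Double cosets of finitely generated subgroups of $\Pi$ are separable [MM], so $\bigcap_m\Pi_mv=\Gamma v$. By dominated convergence $b_{\Pi_mv}|_\Gamma\to b_{\Gamma v}$, so $[b_{\Gamma v}]$ is in the stable image. By continuity, this holds for every $v$ with $[v]\in\Omega(\Gamma)$.

Finally, $A_v$ is a Cauchy kernel with pole at $[v]$. Thus each spanning class in Lemma 2.2(iii) is an integral of classes $[b_{\Gamma v}]$. ∎

The next lemma separates the terms of a series.

**Lemma 2.4.** *Let $\lambda_i$ be distinct nonzero complex numbers, bounded and accumulating only at $0$. Let $P_i$ be polynomials of bounded degree with $\sum\|P_i\||\lambda_i|^{m_0}<\infty$ for some $m_0$. If $\sum P_i(m)\lambda_i^m=0$ for all large $m$, then every $P_i$ is zero.*

*Proof.* Among the nonzero terms, take those with largest $|\lambda_i|$, and among these take those of largest degree. Dividing by their growth rate gives a nontrivial finite sum $\sum c_i\zeta_i^m$ that tends to zero, with distinct $\zeta_i$ of modulus one. This contradicts the invertibility of the Vandermonde matrix. ∎

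In particular, for bounded $\eta_i$, the absolutely convergent sums $\sum\eta_i^b\lambda_i^m$, with $b\ge0$ and $m$ large, determine the multiset of pairs $(\lambda_i,\eta_i)$.

### 2.4. Volume

Put $C_n=(n^3-n)/6$, and let $v_3$ be the volume of the regular ideal tetrahedron. Bucher, Burger and Iozzi [BBI] extend Goncharov's cocycle to an alternating $G_n$-invariant cocycle $B_n$ on all quadruples of flags, with $|B_n|\le C_nv_3$. On a generic quadruple, it is the sum of the volumes of $C_n$ ideal tetrahedra whose shapes $z_J$ are rational functions of the flags.

Let $N$ be compact with empty or toral boundary, and let $\sigma:\pi_1N\to G_n$ preserve a flag on each torus. Triangulate $N$ and choose a flag over each vertex, using the invariant flags on the boundary. The sum of $B_n$ over the tetrahedra is the volume $\mathrm{Vol}(\sigma)$. We use three facts.

* **(V1)** For closed $N$, volume is locally constant on the representation variety [CS].
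* **(V2)** For finite volume hyperbolic $N$, we have $\mathrm{Vol}(\sigma)\le C_n\operatorname{vol}N$, with equality exactly for conjugates of $\iota\circ\mathrm{hol}$ [BBI].
* **(V3)** In that case, the transfer of $\sigma^*[B_n]$ to the continuous bounded cohomology of $G$ is $\mathrm{Vol}(\sigma)/\operatorname{vol}N$ times the volume class [BBI].

Let $\mathcal O$ be the ring of convergent power series in $s$, with fraction field $\mathbb K$. We also use the Fock–Goncharov coordinates of flags [FG]. A generic triple over $\mathbb K$ whose triple ratios are units has the form $hT$, where $T$ is defined over $\mathcal O$ and is generic at $s=0$. The coset $hG_n(\mathcal O)$ is unique, and we call it the *center* of the triple. Two such faces of a quadruple have the same center when the coordinates of their common edge are units.

Up to sign, all these coordinates are monomials in the $z_J$ and $1-z_J$ [GGZ]. So if no $z_J(0)$ is $0$, $1$ or $\infty$, all four faces have a common center. We then call the quadruple *good*.

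## 3. Proof of Main Theorem

### 3.1. Locating the hyperbolic structure

We need volume rigidity along arcs that might leave the character variety. The next lemma is a form of a conjecture of Guilloux [Gu]; see [FS] for $n=2$ and [Sa] for the tetrahedral reflection group. We prove it by Gromov–Thurston smearing.

**Lemma 3.1.** *Let $N=\mathbb H^3/\Pi$ have finite volume, and let $\sigma:\Pi\to G_n(\mathbb K)$ satisfy $\mathrm{Vol}(\sigma_s)\to C_n\operatorname{vol}N$ as $s\to0$. Then $[\sigma_s]\to[\iota\circ\mathrm{hol}]$.*

*Proof.* A fundamental polyhedron defines an equivariant map $\gamma:\mathbb H^3\to\Pi$. Given a tetrahedron $\mathbf x=(x_0,\dots,x_3)$ in $\mathbb H^3$, choose $g\in\Pi\backslash G$ and four flags $F_i$, independently and uniformly. Let $c_s(\mathbf x)$ be the expected value of $B_n$ on the quadruple $\sigma_s(\gamma(gx_i))F_i$.

By (V3), $c_s$ differs from $(\mathrm{Vol}(\sigma_s)/\operatorname{vol}N)\operatorname{vol}$ by the coboundary of a $G$-invariant function of triples. The faces of $\mathbf x$ are $G$-congruent to those of its mirror image $\bar{\mathbf x}$. Hence

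$$c_s(\mathbf x)-c_s(\bar{\mathbf x})=2\,\frac{\mathrm{Vol}(\sigma_s)}{\operatorname{vol}N}\operatorname{vol}(\mathbf x). \tag{3}$$

The quadruple is almost surely generic. If it is not good, then $\lim_{s\to0}B_n\le(C_n-1)v_3$. By (3) and dominated convergence, this has probability at most $2C_n(1-\operatorname{vol}(\mathbf x)/v_3)$.

Let $\mathbf x$ tend to a positively oriented regular ideal tetrahedron $\xi$. Write $Z(g,F)$ for the center of the quadruple when it is good. We claim that for fixed $h\in G$ and independent $F,F'$, the probability that $Z(g,F)=Z(gh,F')$ tends to one.

Divide a smooth path of regular ideal tetrahedra from $\xi$ to $h\xi$ into $m$ steps, and in each step move one vertex at a time. This gives $4m+1$ tetrahedra, with consecutive ones sharing a face. Each has volume $v_3-O(m^{-2})$, because the regular tetrahedron is a critical point of volume. Approximate this chain by a compact one from $\mathbf x$ to $h\mathbf x$, and give each vertex an independent flag. All the quadruples are good, and so have the same center, except with probability $O(1/m)+o(1)$. This proves the claim.

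Now take independent $g,g'\in G$ with smooth compactly supported densities. By Fubini's theorem, with probability tending to one,

$$Z(g,F)=Z(g',F')=Z(\gamma g,F)=\sigma(\gamma)Z(g,F)$$

for every $\gamma$ in a finite generating set. So $\sigma$ is conjugate into $G_n(\mathcal O)$ and has a limit $\sigma_0$. Formula (3) shows that volume is continuous, and (V2) identifies $\sigma_0$. ∎

**Lemma 3.2.** *Suppose $L_n(M)=L_n(M')$. Let $\rho,\rho'$ be the finite volume holonomies, or the maximal cusps of a common admissible $\mathcal P$. Then $\rho$ and $\rho'$ are $G$-conjugate on each component of $\Sigma$, and their boundary germs in rank $n$ coincide.*

*Proof.* Let $Q=M'\cup_\Sigma\overline M$. The generic boundary representations on both components are completely reducible, so equal boundary characters allow the flat bundles to be glued. Both components dominate $L_n(M)$. Hence there is an irreducible conjugation-invariant variety $Y$ of representations of $\pi_1Q$ that dominates both $\chi_0^n(M)$ and $\chi_0^n(M')$. By (V1), volume has a constant value $c$ on $Y$. Let $Y^\circ$ be a dense Zariski open set on which both projections are submersions.

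Take $N=M\cup P$ from Lemma 2.3, or $N=M$ in finite volume. Thrice-punctured spheres are rigid, so $N'=M'\cup P$ is also complete and hyperbolic. The difference $d=\operatorname{vol}N'-\operatorname{vol}N$ is the difference of the volumes of the two convex cores.

Restriction from $N$ to $M$ is a submersion at the geometric character. By curve selection, there is an arc $\sigma_s$ of representations of $\pi_1N$, starting at $\iota\circ\mathrm{hol}$, whose restriction to $M$ lifts to a meromorphic arc $y_s\in Y^\circ$. Gluing $y_s|_{M'}$ to $\sigma_s|_P$ gives a meromorphic arc $\sigma'_s$ for $N'$. Compute volumes with triangulations and flags that agree on $\Sigma$. This gives

$$\mathrm{Vol}(\sigma'_s)=\mathrm{Vol}(\sigma_s)+c.$$

By (V2), $c\le C_nd$. Exchanging $M$ and $M'$ gives $-c\le-C_nd$. So $\mathrm{Vol}(\sigma'_s)\to C_n\operatorname{vol}N'$, and Lemma 3.1 gives $[y_s|_{M'}]\to[\iota\rho']$.

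On a component of higher genus, $\iota\rho$ and $\iota\rho'$ are therefore conjugate. Both are Zariski dense in $\iota(G)$, which is its own normalizer, so they are $G$-conjugate. On a torus, (1) shows that the logarithmic eigenvalue vectors of two generators have limiting ratio equal to the cusp shape. So the lattices $\Lambda_j$ agree too.

Finally, a neighborhood of $y_s$ maps onto a common open subset of the two boundary germs, for arbitrarily small $s$. The germs are smooth, so they coincide. ∎

### 3.2. Boundary of higher genus

*Proof of (a).* Otherwise there are counterexamples $M_m$ with ranks $n_m\to\infty$. By Lemma 2.1, we may assume that one $\mathcal P$ is admissible for $M$ and for all of them. Write $M',\rho',\Gamma'$ for the $m$-th manifold and its maximal cusp.

Let $a_j\in G$ conjugate $\rho$ to $\rho'$ on the $j$-th pair of pants, and normalize $a_1=1$. The orientations agree, so $a_jD_j^+$ is a component of $\Omega(\Gamma')$. Put $\Gamma'_{ji}=a_j^{-1}\Gamma'a_i$.

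Let $k<n_m$, and let $\nu_0$ be compactly supported in $D_i^+$. Set

$$\nu=\sum_{\gamma\in\Gamma}\gamma\nu_0,\qquad \nu'=\sum_{\gamma\in\Gamma'}\gamma a_i\nu_0.$$

By Lemma 3.2, some class in $PH^1(\Gamma';V_k)$ has the same boundary values as $[\nu]$. Its components in the $H_j^+$ are those of $[\nu']$, so it equals $[\nu']$ by Lemma 2.2(iii).

Apply Lemma 2.2(i) to $\nu-a_j^{-1}\nu'$, in a target coordinate that makes $D_j^-$ the unit disc. Since $\nu_0$ is arbitrary, and writing $\dot\gamma$ for the derivative, we get

$$\sum_{\gamma\in\Gamma}(\gamma z)^b\dot\gamma(z)^{k+1}=\sum_{\gamma\in\Gamma'_{ji}}(\gamma z)^b\dot\gamma(z)^{k+1}\qquad(z\in D_i^+,\ b\ge0). \tag{4}$$

The sums run over those $\gamma$ with $\gamma D_i^+\subset D_j^-$. On both sides this omits $\Delta_j$ if $i=j$, and nothing otherwise.

For a torus, choose coordinates $g,g'\in G$ in which its group acts by the same translations $\Lambda$. Subtract a polynomial from the potential of $\nu$ so that $u(z+\omega)-u(z)=c\bar\omega$. Then $c$ is the mean of $\nu$ on $\mathbb C/\Lambda$. It follows that

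$$\sum_{\gamma\in\Lambda\backslash g\Gamma}\dot\gamma(z)^{k+1}=\sum_{\gamma\in\Lambda\backslash g'\Gamma'}\dot\gamma(z)^{k+1}\qquad(z\in D_1^+). \tag{5}$$

Now let $m\to\infty$. Fix a disc $U\subset D_i^+$ with disjoint $\Delta_i$-translates. Its images under $\Gamma'_{ji}$ are disjoint. So these subsets of $G$ are uniformly discrete, and an area estimate bounds $\sum|\dot\gamma(z)|^2$ in (4) and (5), independently of $m$, for $z\in U$. The terms with $|\dot\gamma(z)|\ge\epsilon$ lie in a compact set.

After passing to a subsequence, the index sets converge on compact sets, and the limit sets satisfy (4) and (5) for every $k\ge2$. By Lemma 2.4, the two sides of (4) have the same 1-jets at every $z\in U$. The sets are countable and $U$ is not, so they contain the same Möbius maps. Thus $\Gamma'_{ji}\to\Gamma$. In the same way, (5) gives elements of $g'\Gamma'$ that converge to $g$ followed by a translation.

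In particular $\Gamma'\to\Gamma$. Finite presentability and uniform discreteness give homomorphisms $\psi:\Gamma\to\Gamma'$ converging to the inclusion. Choose $a_j$ within $\Gamma'a_j$ so that $a_j\to1$. For large $m$, uniform discreteness forces $\psi$ to be conjugation by $a_j$ on $\Delta_j$. It also forces $\psi$ to take each rank two cusp group to the corresponding one of $\Gamma'$, respecting the marking.

Thus $\psi$ keeps $\mathcal P$ and the $\mu_j$ parabolic. Their traces are local coordinates, since $PH^1(\Gamma;V_1)=0$. So $\psi$ is a conjugation. It fixes $\Delta_1$, so it is the identity, and every $a_j$ equals $1$.

Now $\Gamma\subset\Gamma'$, and every component of $\Omega(\Gamma)$ is a component of $\Omega(\Gamma')$. The domains are therefore equal. Under $\Gamma'$ the discs $D_j^+$ are still inequivalent and still have stabilizers $\Delta_j$. Hence $\Gamma=\Gamma'$.

We obtain a homeomorphism $M\to M'$ whose boundary map is a product $T$ of Dehn twists along $\mathcal P$. By Lemma 3.2, $T$ fixes the conjugacy class of the boundary holonomy. Suppose it twists $r$ times along a curve $a$, and consider two adjacent pants groups that share $a$. Up to conjugation, $T$ fixes the first and conjugates the second by $a^r$. Both have trivial centralizer in $G$, so $\rho(a)^r=1$ and $r=0$.

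So the identity of $\Sigma$ extends for large $m$, a contradiction. ∎

### 3.3. Torus boundary

Assume that $\Sigma$ consists of tori and that $L_n(M)=L_n(M')$ for infinitely many $n$. We will recover the sets $S_l$ of cusp vectors.

**Letting the rank vary.** Let $U_\kappa$ be the quotient of $U(\mathfrak{sl}_2)$ in which the Casimir element equals $\kappa$, as in Feigin [Fe]. Put $\mathfrak g=U_\kappa/\mathbb C=\bigoplus_{k\ge1}V_k$. Its bracket is polynomial in $\kappa$, and $[V_k,V_l]\subset\bigoplus_{r<k+l}V_r$. For a sequence of distinct values $\kappa_n$, it maps onto the Lie algebra of $G_n$, with kernel $\bigoplus_{k\ge n}V_k$.

**Lemma 3.3.** *Let $R$ be a local Artin $\mathbb C$-algebra with maximal ideal $\mathfrak m$, and choose finitely many $t_{jk}\in\mathfrak m$.*

*(i) There is a deformation $\rho_t:\Gamma\to\exp(\mathfrak m\otimes\mathfrak g)\rtimes G$, unique up to conjugacy, whose restriction to each $\Lambda_j$ is conjugate by some $s_j$ to (1), with $X_j=e+\sum t_{jk}f^k$ and some polynomial $\varphi_j$ over $\mathfrak m$.*

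*(ii) The $\varphi_j$ are the same for $\Gamma$ and $\Gamma'$.*

*(iii) If classes in $H^1(\Gamma;R\otimes\mathfrak g)$ and $H^1(\Gamma';R\otimes\mathfrak g)$ agree on every $\mu_j$, then they agree on every $\Lambda_j$.*

*Proof.* The invariants of $\mu_j$ in $R\otimes\mathfrak g$ are the polynomials in $X_j$. This holds modulo $\mathfrak m$, and follows in general by subtracting one order at a time. So invariants, and automorphisms of (1), lift along surjections of Artin algebras.

Induct on the length of $R$. The obstruction to lifting vanishes on the boundary, because (1) lifts, and so it vanishes by (C1). A lift differs from (1) by an element of $\bigoplus H^1(\Lambda_j;\mathfrak g)$. By (C2), this space is the direct sum of $H^1(\Gamma;\mathfrak g)$ and the span of the classes $\bar\omega e^k$. So there is exactly one way to correct the lift and the $\varphi_j$. This proves (i). The same induction on $\Lambda_j$ puts any deformation of it in the form (1).

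Working over $\mathbb C[\kappa]$ shows that each Taylor coefficient of $\varphi_j(t)$ is polynomial in $\kappa$. For $\kappa=\kappa_n$ with $n$ large, it is a Taylor coefficient of the boundary germ. Lemma 3.2 gives equality for infinitely many $\kappa_n$, and (ii) follows.

Applying this over $R[\epsilon]/(\epsilon^2)$ shows that the two groups in (iii) have the same image in the cohomology of the boundary. Moreover, restriction to the $\mu_j$ is injective. This follows from (C2) by induction on length, using the long exact sequence and the lifting of invariants. Together these give (iii). ∎

From now on, let $R$ be a truncated polynomial ring in the variables $t_{lk}$, $5\le k\le K$. Both $K$ and the truncation order are arbitrary. For a multi-index $\alpha$, put $|\alpha|=\sum\alpha_{lk}$ and $\|\alpha\|=\sum k\alpha_{lk}$. The spaces $t^\alpha V_k$ with $\alpha\ne0$ and $k\le\|\alpha\|-|\alpha|+1$ span a finite-dimensional nilpotent Lie algebra $\mathfrak n$. The induction above takes place in $\exp(\mathfrak n)\rtimes G$.

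Choose $\kappa$ so that $U_\kappa$ is the even part of the Weyl algebra. This is the space of even polynomials in $x,y$ with the Moyal product, normalized by $[x,y]=\frac12$. Left and right multiplications are commuting differential operators, so they act on meromorphic functions. With derivatives placed on the right,

$$\operatorname{ad}a=a\big(x+\tfrac14\partial_y,\,y-\tfrac14\partial_x\big)-a\big(x-\tfrac14\partial_y,\,y+\tfrac14\partial_x\big). \tag{6}$$

**A Poincaré series of large weight.** Fix a cusp $i$ and a large integer $m$. Below, $C$ denotes constants independent of $m$. Constants implicit in $O(\cdot)$ may depend on $m$.

Solve $[X_i,H]=(2m+1)y^{2m}$ one order at a time in $t$, by integrating in $y$. This gives $H=\sum t^\alpha H_\alpha$ with $H_0=y^{2m+1}/x$. By (6), $H_\alpha$ is a sum of terms

$$r(m)\,y^{2m+1+a}x^{-1-b},\qquad 0\le a,b\le C,\quad a-b\le2\|\alpha\|, \tag{7}$$

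where $a,b$ are even and $r$ is a rational function of degree at most $-|\alpha|$. Modulo polynomials, $H$ commutes with every polynomial in $X_i$.

A *frame* at $v=\gamma v_i$ is an element $\rho_t(\gamma)s_i\exp(qX_i)$ with $q\in\mathbb C$. It has the form $\exp(a)g$, with $a\in\mathfrak n$ and $gx=v$. Varying $q$ adds multiples of $v$ to $gy$.

We can arrange $gy=\check v$ with $q$ bounded and $\|\gamma\|=O(|v|)$. Then $\|a\|=O(|v|^C)$. To see this, follow the geodesic from a base point to its $\gamma$-translate. It writes $\gamma$ as a product of bounded elements and cusp elements $\gamma_r$, with $\sum(1+\log\|\gamma_r\|)\le C(1+\log\|\gamma\|)$, and $\rho_t$ grows polynomially on cusp groups.

Let $H_v$ be the image of $H$ under this frame. By (7), on the unit sphere of $\mathbb C^2$, its derivatives of order $r$ are

$$O\big(|v|^{C-2m}\operatorname{dist}(\cdot,[v])^{-C-r}\big). \tag{8}$$

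So $b(\gamma)=\sum_{v\in S_i}(\rho_t(\gamma)H_v-H_{\gamma v})$ is an absolutely convergent cocycle with polynomial values. Define $b'$ for $\Gamma'$ in the same way.

**Lemma 3.4.** *For large $m$, the classes of $b$ and $b'$ agree on every $\Lambda_j$.*

*Proof.* Conjugate so that $s_j=1$ and $v_j=x$. For $v\ne v_j$ we have $\operatorname{dist}([v_j],[v])\ge1/(C|v|)$. By (8), the $m$-jets at $[v_j]$ of these $H_v$ are summable. Choose a polynomial $J$ with their sum as its jet, in each homogeneous degree.

Subtract $\delta J$ from $b$, and also subtract $\delta H$ if $i=j$. The value of the result on $\mu_j$ is divisible by $x^{m-C}$. For $r\ge1$, the operator $\exp(\operatorname{ad}e)-1$ maps the multiples of $x^{r-1}$ onto the multiples of $x^r$. Each of the boundedly many corrections in $t$ loses at most $C$ further powers of $x$. So this value lies in the image of $\rho_t(\mu_j)-1$.

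Thus on $\mu_j$ the class of $b$ is $[\delta H]$ if $i=j$, and zero otherwise. The same holds for $b'$, and Lemma 3.3(iii) applies. ∎

**Residues.** Keep $s_j=1$. Use the coordinates $p=x^2$ and $z=y/x$, and put $E=p\partial_p$. Then $\operatorname{ad}e=\partial_z$. Filter the operator algebra $\mathcal B=\mathbb C[z,\partial_z,p^{\pm1},E]$ by giving $p$ and $E$ degree one, and $z$ and $\partial_z$ degree zero. We have $\partial_y=x^{-1}\partial_z$ and $\partial_x=x^{-1}(2E-z\partial_z)$. So by (6), the operator $\operatorname{ad}(p^ka(z))$ has degree at most $k$, with degree $k$ part

$$p^k\big(a(z-\theta)-a(z+\theta)\big),\qquad\theta=E/(2p). \tag{9}$$

There is a dressing operator $W=1+\sum t^\alpha W_\alpha\in R\otimes\mathcal B$ with $W\operatorname{ad}X_j=\partial_zW$. It is obtained by solving $[\partial_z,W]=W\sum t_{jk}\operatorname{ad}f^k$, integrating coefficients from $z=0$. By (9), $W_\alpha$ has degree at most $\|\alpha\|$. Its part of that degree does not involve $\partial_z$, and vanishes at $z=0$.

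The operator $W\operatorname{ad}\varphi_j(X_j)W^{-1}$ commutes with $\partial_z$. It kills the functions $W(X_j^r)$, which are independent of $z$ and congruent to $p^r$ modulo $\mathfrak m$. So it has the form $\partial_z\Phi$, where $\Phi$ is nilpotent with coefficients independent of $z$. After applying $W$, the element $\omega\in\Lambda_j$ therefore acts by

$$T_\omega=\exp(\bar\omega\,\partial_z\Phi)\circ(\text{translation by }\omega).$$

This action fixes functions that are independent of $z$.

Let $\omega_1,\omega_2$ generate $\Lambda_j$. For a cocycle $u$ whose values are entire in $z$, put

$$I(u)=(T_{\omega_1}-1)\partial_z^{-1}u(\omega_2)-(T_{\omega_2}-1)\partial_z^{-1}u(\omega_1).$$

This does not depend on the primitives, and it vanishes on coboundaries.

Suppose $u=\delta F$, where $F$ is meromorphic with one lattice orbit of poles. Then $I(u)$ compares the two continuations of a primitive of $F$ around a period parallelogram. Hence $I(u)=2\pi i\operatorname{Res}F$, for a suitable ordering of the generators.

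By (8), the sum of $WH_v$ over a $\Lambda_j$-orbit in $S_i\setminus\{v_j\}$ is such an $F$. The term $v=v_j$, if present, is entire. Therefore

$$I(Wb)=2\pi i\sum_{v\in\Lambda_j\backslash(S_i\setminus\{v_j\})}\operatorname{Res}_{[v]}WH_v. \tag{10}$$

By Lemma 3.4, this quantity is the same for $\Gamma$ and $\Gamma'$.

To evaluate a term, put $c=\det(v_j,v)$ and choose the representative $v$ with $|v|=O(|c|)$. Changing the frame at $v$ does not change the residue. Neither does applying $\exp(qX_j)$, which $W$ turns into a translation. So we may replace the frame by

$$\tau=\exp(a)g,\qquad gx=cy,\quad gy=-x/c,\quad \|a\|=O(|c|^C).$$

Let $p^ka_{lk}(z)$ be the $V_k$-component of the coefficient of $t_{lk}$ in $a$. Put $h_{lk}(\theta)=a_{lk}(-\theta)-a_{lk}(\theta)$.

We have $gH_0=-c^{-2m-2}p^m/z$. By (7), (9) and the definition of $\mathfrak n$, the coefficient of $t^\alpha$ in $\operatorname{Res}_0W\tau H$ is

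$$-c^{-2m-2}p^m\Big(\frac1{\alpha!}\prod_{l,k}\big(p^kh_{lk}(m/2p)\big)^{\alpha_{lk}}+\text{terms of degree}<\|\alpha\|\text{ in }(m,p)\Big). \tag{11}$$

Indeed, the $H_\alpha$ with $\alpha\ne0$ and the remaining components of $a$ contribute only in lower degree. The top part of $W$ equals $1$ at the simple pole.

After clearing a denominator in $m$ that does not depend on $v$, the bracket in (11) is a polynomial in $m$ and $p^{\pm1}$ of bounded degree, with coefficients $O(|c|^C)$. Apply Lemma 2.4 to (10) with $\lambda=c^{-2}$, and take top degrees. For each value of $c^2$, the finite sum of $\prod h_{lk}^{\alpha_{lk}}$ over the orbits with that value is then the same for $\Gamma$ and $\Gamma'$.

This holds for every $\alpha$. So the finite multisets of tuples $(h_{lk})$ agree.

**Lemma 3.5.** *Let $u_1,u_2$ be distinct cusp vectors of $\Gamma$. Let $r$ be the linear map that fixes $u_1$ and negates $u_2$. After conjugating $\Gamma'$ in $G$, we have equalities of multisets*

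$$S_l\sqcup rS_l=S'_l\sqcup rS'_l\qquad\text{for all }l. \tag{12}$$

*Proof.* We may take $u_1=v_j$ and $u_2\in S_i$. We compute $a_{lk}$ for this pair.

For $v\ne u_1$, the jet of $A_v$ at $[u_1]$ of order $2k-4$ is $O(|v|^{-5})$, which is summable. The same holds at every cusp. The argument of Lemma 3.4 and (C2) now show that, after a conjugation, the derivative of $\rho_t$ in $t_{lk}$ is $b_{S_l}/(2k+1)$.

Write $\tau=f_1^{-1}f_2$, where $f_s$ is a frame at $u_s$. To first order in $t_{lk}$, we have $f_s=(1+t_{lk}\sigma_s)g_s$. So in the frame $g_1$, the form $p^ka_{lk}$ is the $V_k$-component of $\sigma_2-\sigma_1$.

By (1), on the stabilizer of $u_s$ the coboundary of the jet

$$\sigma_s+\frac1{2k+1}\sum_{v\in S_l}A_v-\mathbf 1_{S_l}(u_s)\,g_sw_k$$

is a multiple of $\bar\omega u_s^{2k}$. For a parabolic $\gamma$, the operator $\gamma-1$ raises a vanishing order less than $2k$ by exactly one. So this jet vanishes through order $2k-5$.

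Take $a+b=2k$ with $a,b\ge5$. The coefficient of $u_1^au_2^b$ in $(2k+1)(\sigma_2-\sigma_1)$ is then obtained by expanding each $A_v$ at $[u_1]$, subtracting its expansion at $[u_2]$, and summing. Polynomials cancel, as do the terms $v=u_1,u_2$. For $v=\xi u_1+\eta u_2$, we may replace $A_v$ by $(u_2/(\xi c))^{2k+1}/v$. The coefficient is therefore

$$(-1)^ac^{-2k-1}\sum_{v\in S_l\setminus\{u_1,u_2\}}\xi^{-b-1}\eta^{-a-1}.$$

The polynomial $h_{lk}$ records these coefficients for odd $a,b$. Only finitely many orbits of pairs have a given $c^2$, and $K$ is arbitrary. So one pair of cusp vectors of $\Gamma'$, with the same labels and the same $c^2$, matches these sums for all $l$ and $k$. Move it to $(u_1,u_2)$.

Lemma 2.4, applied to the pairs $((\xi\eta)^{-2},\xi^{-2})$, shows that the multisets $\{(\xi^2,\eta^2)\}$ agree for each $l$. This is (12). ∎

*Proof of (b).* Assume (1). We first remove the ambiguity in (12) by a good choice of $(u_1,u_2)$. Put $S=\bigcup S_l$ and $S'=\bigcup S'_l$.

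Fix three vectors in $S$. For each $\gamma\in\Gamma$, two of their images lie in $S'$, or two lie in $rS'$. Pairs with a given determinant form boundedly many orbits, and an element of $G$ is determined by the image of a pair. So $\Gamma$ is covered by at most $B$ cosets of $\Gamma\cap\Gamma'$ and $\Gamma\cap r\Gamma'r^{-1}$, where $B$ does not depend on $(u_1,u_2)$.

By Neumann's lemma [Ne], one of these subgroups has index at most $B$. Replace $S'$ by $rS'$ if necessary. Then each $S'_l$ is invariant under the intersection $\Gamma_0$ of all subgroups of $\Gamma$ of index at most $B$.

The function $\mathbf 1_{S_l}-\mathbf 1_{S'_l}$ is $\Gamma_0$-invariant, and by (12) it changes sign under $r$. If it is nonzero, its support is a discrete spanning set of vectors preserved by $\Gamma_0$ and $r$. In that case, the half-turn about the geodesic from $[u_1]$ to $[u_2]$ lies in a lattice containing $\Gamma_0$.

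Only finitely many lattices contain $\Gamma_0$ [Wa], and each has finitely many conjugacy classes of involutions. So this happens for only finitely many $\Gamma_0$-orbits of pairs. Choose any other pair.

We obtain a linear map of determinant $\pm1$ that takes $S'_l$ to $S_l$ for every $l$. Its image in $G$ conjugates $\Gamma'$ into the group $\widehat\Gamma$ of elements preserving every $S_l$. It identifies the marked cusp groups up to the sign of the determinant. The group $\widehat\Gamma$ is a lattice containing $\Gamma$, with one cusp for each $l$. Its cusp stabilizers fix a vector up to sign, so they consist of translations. The orbifold $\mathbb H^3/\widehat\Gamma$ satisfies (3).

Now assume (3), with orbifold $O$. By transfer, $H^*(O;V_k)$ injects into $H^*(M;V_k)$, so deformations for $O$ are unobstructed. By Poincaré duality, $\dim H^1(O;V_k)$ is at least the number of cusps. The deformations of $O$ therefore fill open subsets of both $\chi_0^n(M)$ and $\chi_0^n(M')$. An overall sign replaces boundary characters by their duals, and duality preserves $\chi_0^n$. This gives (2), and (2) implies (1).

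Finally, a link group in $S^3$ is generated by its meridians, which are the elements $\exp(v^2)$ with $v\in S$. So for links, the conjugation above takes $\Gamma'$ onto $\Gamma$. The resulting isometry preserves meridians and longitudes up to a common sign, and it extends to an orientation-preserving homeomorphism of $S^3$. ∎

**Remarks.**

1. In case (a), for $n\ge n_0$, an orientation-preserving mapping class of $\Sigma$ extends over $M$ if and only if it preserves $L_n(M)$. This is the theorem applied to $M$ with a new boundary marking.
2. The number $n_0$ comes from compactness. The proof does not estimate it, nor decide whether one rank works for all $M$.
3. The theorem concerns the geometric component over $\mathbb C$. It makes no claim about the image of the whole character variety, or about the union of the Galois conjugates of $L_n(M)$.
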